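\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\epsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Singularities of Symplectic Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions to symplectic curvature flow on $\CP^n$, $n\geq 3$, which start at the Fubini--Study form and collapse the Lagrangian $\RP^n$ in arbitrarily short time. This disproves the maximal existence time conjecture of Streets and Tian in every real dimension at least six. In dimension four we sharpen their long time existence obstruction, showing that the Ricci curvature is unbounded at any finite time singularity. Some open problems are collected at the end.
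\end{abstract}
\maketitle

\section{Introduction}

A basic feature of K\"ahler--Ricci flow is that its singular time is known in advance. By the theorem of Tian and Zhang \cite{TZ}, the solution is smooth for exactly as long as its cohomology class is K\"ahler. Streets and Tian \cite{ST} extended the flow to all symplectic manifolds, and conjectured that this feature survives. In this paper we show that it does not.

Let $(M^{2n},\omega,J)$ be a compact almost K\"ahler manifold with metric $g$. Let $p\in 2\pi c_1$ be its Chern--Ricci form, and let $\Ric^{-J}$ be the $J$-anti-invariant part of the Ricci tensor. \emph{Symplectic curvature flow} is the system
\begin{equation}\label{flow}
\partial_t\omega=-2p,\qquad \partial_t g=-2p^{1,1}(\cdot,J\cdot)-2\Ric^{-J},
\end{equation}
written here as in \cite{LW}. By \cite[Theorems 1.6 and 1.10]{ST} there is a unique solution on a maximal interval $[0,T)$, and $|\Rm|$ is unbounded if $T<\infty$.

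Let $T^*$ be the supremum of the times $t$ for which there is a path of symplectic forms $\omega_s$, $0\le s\le t$, starting at $\omega_0$ and with $[\omega_s]=[\omega_0]-4\pi s\,c_1$. Clearly $T\le T^*$. The conjecture of \cite[\S 10]{ST} asserts that
\begin{equation}\label{conj}
T=T^*.
\end{equation}
(There $T^*$ is defined using the cone of all symplectic classes. This can only increase it, so our examples apply to either definition.)

Later work has given a blow-up criterion in terms of the Chern curvature in dimension four \cite{Kel}, stability of K\"ahler--Einstein structures \cite{Sm}, a classification of four-dimensional static solutions \cite{Ba}, and many homogeneous solutions \cite{Po,LW}. The latter include a shrinking soliton on a noncompact eight-dimensional Lie group. The analogue of \eqref{conj} for pluriclosed flow was recently proved on K\"ahler manifolds by Streets \cite{Str}. To our knowledge, no compact solution of \eqref{flow} with $T<T^*$ was known.

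\begin{thm}\label{main}
Let $n\ge3$ and $\eta>0$. There is an almost complex structure $J_0$ on $\CP^n$, compatible with the Fubini--Study form $\omega_{FS}$, such that the solution of \eqref{flow} starting at $(\omega_{FS},J_0)$ has maximal existence time $T<\eta$. Along this solution $\RP^n$ is Lagrangian and totally geodesic, and its induced metric is $\eps(t)$ times the metric of curvature one, where
\[
\eps(t)\le K(T-t)^{6/5}.
\]
In particular $\sup|\Rm|\geq c\,(T-t)^{-6/5}$, so the singularity is of Type II.
\end{thm}

Since $T^*$ is positive and depends only on $\omega_0$, and products of solutions are solutions, we obtain the following.

\begin{cor}
Conjecture \eqref{conj} is false in every real dimension $2n\geq6$. For $n\geq 3$ and any compact symplectic manifold $X$, the product form on $\CP^n\times X$ has compatible almost complex structures with arbitrarily small existence time.
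\end{cor}

Our construction does not work in dimension four, and there \eqref{conj} remains open. In that dimension we improve \cite[Theorem 1.10]{ST} instead. Let $D$ denote the Levi-Civita connection.

\begin{thm}\label{ricci}
Let a solution of \eqref{flow} on a compact manifold $M^{2n}$ have maximal existence time $T<\infty$. Then $|\Ric|+|DJ|^2$ is unbounded on $M\times[0,T)$. If $2n=4$, then
\[
\limsup_{t\to T}|\Ric|_{C^0}=\infty .
\]
\end{thm}

\begin{rmk}
For Ricci flow this is \v Se\v sum's theorem \cite{Se}, and we use a blow-up argument of the same kind (see also \cite{LoW}). The new point is that in dimension four a lower bound on $\Ric$ gives a bound on $DJ$. This rests on a refinement of the evolution equations in \cite[Proposition 7.8]{ST} and \cite[Theorem B]{Kel}.
\end{rmk}

\begin{rmk}
Near $\RP^n$ the solutions in Theorem \ref{main} are almost K\"ahler perturbations of the Ricci-flat metrics of Stenzel \cite{Ste}. The Nijenhuis tensor makes the Stenzel parameter $\eps$ drift. The main estimate says that a fast drift persists long enough to drive $\eps$ to zero, forwards or backwards in time. So a solution which stays smooth must drift slowly, and a continuity argument in $\eps(0)$ then produces a singular solution.

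Singularities near stationary cones were constructed by Vel\'azquez \cite{Ve} and Stolarski \cite{Sto} using spectral methods. Appleton \cite{Ap} found Eguchi--Hanson singularities of Ricci flow, and Neves \cite{Ne} showed that Lagrangian mean curvature flow forms singularities which are not forced by topology. We do not use these results. We do borrow three ideas: locating a singular solution at the threshold of a one-parameter family, as in \cite{GZ}; proving estimates by scaling and a Liouville theorem, as in \cite{Si}; and bounding the derivative of a positive function in terms of its size, as in Glaeser's inequality \cite{Gl}.
\end{rmk}

The paper is organized as follows. In \S\ref{back} we recall what is needed from \cite{ST}. In \S\ref{sym} we reduce the flow on $\CP^n$ to one space variable, and in \S\ref{est} we prove maximum principle estimates for the reduced system. Theorem \ref{main} is proved in \S\ref{constr} and Theorem \ref{ricci} in \S\ref{four}. Open problems are discussed in \S\ref{open}.

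\section{Background on Symplectic Curvature Flow}\label{back}

Set $\cF=|\Rm|^2+|D^2J|^2+|DJ|^4$. By \cite[Proposition 6.2, proof of Proposition 8.2, Theorem 7.10]{ST} and the Cauchy--Schwarz inequality,
\begin{equation}\label{basic}
\partial_tg=-2\Ric+DJ*DJ,\qquad |DJ|^2\le K_n|\Rm|,\qquad (\partial_t-\Delta)\cF\le K_n\cF^{3/2}.
\end{equation}
By \cite[Theorem 8.1]{ST}, if $\cF\le K^2$ on $M\times[t-K^{-1},t]$, then $|D^l\Rm|+|D^{l+2}J|\le K_{l,n}K^{1+l/2}$ at time $t$.

Solutions depend continuously on their initial data in $C^\infty$, on any compact subinterval of $[0,T)$. Indeed, \eqref{basic} and the equations for higher derivatives in \cite[Theorem 7.10]{ST} propagate $C^l$ bounds for a time depending only on $\sup\cF$. One then applies Arzel\`a--Ascoli and uniqueness on finitely many such intervals.

\begin{lemma}\label{blow}
If $T<\infty$, there are $t_i\to T$ and $P_i\in M$ with $\cF(P_i,t_i)\to\infty$ and the following property. No subsequence admits charts of a fixed size centered at $P_i$ in which the metrics $g(t_i)$ are equicontinuous and uniformly equivalent to the Euclidean metric.
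\end{lemma}

\begin{proof}
Choose $(P_i,t_i)$ with $K_i^2:=\cF(P_i,t_i)=\sup_{M\times[0,t_i]}\cF\to\infty$. For the structures $(K_ig(t_i),J(t_i))$, the curvature, $DJ$, and all their derivatives are uniformly bounded. Suppose such charts exist. After linear changes of coordinates, $K_ig(t_i)$ converges locally uniformly to the Euclidean metric. The volume of the unit ball at $P_i$, and hence the injectivity radius at $P_i$, is then bounded below. So a subsequence converges smoothly, and the limit is isometric to $\mathbb R^{2n}$. By \eqref{basic} the limit has $DJ=0$, so $\cF=0$. But $\cF=1$ at its base point.
\end{proof}

\section{Evolution Equations for Symmetric Solutions}\label{sym}

Let $m=n-1\geq1$. Every point of $\CP^n$ has the form $[\cos r\,e_0-i\sin r\,e_1]$, where $0\le r\le\pi/4$ and $e_0,\dots,e_n$ is an orthonormal basis of $\mathbb R^{n+1}$. The set $\{r=0\}$ is $\RP^n$. For $1\le j\le m$ put
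\[
\sigma=\langle de_0,e_1\rangle,\qquad \sigma_j=\langle de_0,e_{j+1}\rangle,\qquad \tau_j=-\langle de_1,e_{j+1}\rangle .
\]
Then $d\sigma=\sum\sigma_j\wedge\tau_j$. Modulo the $\mathfrak{so}(m)$ part of the Maurer--Cartan form, $d\sigma_j=\tau_j\wedge\sigma$ and $d\tau_j=\sigma\wedge\sigma_j$. We normalize $\omega_{FS}=d(\frac12\sin2r\,\sigma)$.

Call $(\omega,J)$ \emph{symmetric} if it is $O(n+1)$-invariant and complex conjugation takes it to $(-\omega,-J)$. By uniqueness, the flow preserves this condition. A point with $0<r<\pi/4$ is fixed by $O(m)$. It is also fixed by conjugation composed with the reflection in $e_1$, which reverses $\omega,\sigma,\tau_j$ and preserves $dr,\sigma_j$. Hence a symmetric solution starting at $\omega_{FS}$ has the form
\begin{equation}\label{ansatz}
\omega=d(x\sigma),\qquad g=\frac{dx^2}{H}+H\sigma^2+x\sum_j\left(e^u\sigma_j^2+e^{-u}\tau_j^2\right).
\end{equation}
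Here $x=x(r,t)$ is odd in $r$ and $x_r>0$ for $r<\pi/4$. We regard $u$ and $H>0$ as functions of $(x,t)$, and subscripts $t$ denote derivatives at fixed $x$. Conversely, any $u$ and $H>0$ define an almost K\"ahler structure on the regular orbits.

The map to $(e_0,\xi)=(e_0,xe_1)$ identifies a neighborhood of $\RP^n$ with a disc bundle in $T^*\RP^n$. Put $A=xe^u$. In the horizontal-vertical splitting, $g=\gamma\oplus\gamma^{-1}$, where
\begin{equation}\label{tip}
\gamma=A\,g_{\RP^n}+(H-A)\,x^{-2}\,\xi\otimes\xi .
\end{equation}
So $g$ is smooth along $\RP^n$ exactly when $A$ and $H$ are smooth even functions of $x$ with
\[
A(0)=H(0)=:\eps>0.
\]
The submanifold $\RP^n$ is fixed by conjugation, so it is Lagrangian and totally geodesic. Its metric is $\eps\,g_{\RP^n}$.

Throughout we write
\begin{equation}\label{defs}
\begin{gathered}
S=e^u-e^{-u},\qquad C=e^u+e^{-u},\qquad q=H/x,\\
w=Hu_x+S,\qquad V=H_x+m(q-C).
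\end{gathered}
\end{equation}
The functions $w$ and $V$ are smooth and odd in $x$. The Laplacian on functions of $x$ is $\Delta=H\partial_x^2+(H_x+mq)\partial_x$.

Take the $(1,0)$-forms $\theta^0=dx/\sqrt H+i\sqrt H\sigma$ and $\theta^j=\sqrt x\,(e^{u/2}\sigma_j+ie^{-u/2}\tau_j)$. Apart from the $\mathfrak{so}(m)$ terms, the structure equations $d\theta^a=-\kappa^a_b\wedge\theta^b+N^a$ hold with the skew-Hermitian matrix $\kappa$ and torsion $N$ given by
\begin{equation}\label{chern}
\begin{gathered}
\kappa^0_0=\tfrac i2H_x\sigma,\qquad \kappa^j_j=\tfrac i2(q-C)\sigma,\qquad \kappa^j_0=\frac{2q\,\theta^j+(w-2S)\bar\theta^j}{4\sqrt H},\\
N^0=0,\qquad N^j=\frac{w}{4\sqrt H}\,\bar\theta^0\wedge\bar\theta^j .
\end{gathered}
\end{equation}
The torsion has type $(0,2)$, so this is the Chern connection, and
\begin{equation}\label{p}
p=i\,d\tr\kappa=-\tfrac12d(V\sigma).
\end{equation}
Thus $w=0$ means that $J$ is integrable, and the solutions of $w=V=0$ are the Stenzel metrics.

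Let $\rho_x,\rho_\sigma,\rho_+,\rho_-$ be the eigenvalues of $\Ric$ in the directions of $dx,\sigma,\sigma_j,\tau_j$. The standard formulas for metrics on these orbits (see \cite[\S2]{CGLP}) give
\begin{equation}\label{ric}
\rho_\sigma-\rho_x=\frac m2\Big(Hu_x^2-\frac{S^2}H\Big),\qquad \rho_+-\rho_-=-\Delta u+\frac{SC}H-\frac{mS}x,\qquad \rho_++\rho_-=-\frac Vx .
\end{equation}

\begin{prop}\label{evol}
Let $\cL=\partial_t-H\partial_x^2-(mq-V)\partial_x$. Along a symmetric solution,
\begin{align}
u_t&=Hu_{xx}+mCu_x+mS/x-SC/H,\label{ueq}\\
\cL H&=mS^2-mq^2-\tfrac m2w^2,\label{Heq}\\
H\cL w&=w\left[CV+4(m-1)-mq^2+(\tfrac{3m}2-1)Sw-\tfrac m2w^2\right],\label{weq}\\
H\cL V&=-mq^2V+m(C-\tfrac m2q)w^2-mHww_x,\label{Veq}\\
\dot\eps&=\lim_{x\to0}q(V+mw).\label{epseq}
\end{align}
\end{prop}

\begin{proof}
By \eqref{flow} and \eqref{p}, at a fixed point of $M$ the time derivatives of $x$, $u$ and $\log H$ are $V$, $\rho_--\rho_+$ and $V_x+\rho_x-\rho_\sigma$. Together with \eqref{ric}, this gives \eqref{ueq} and
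\[
H_t=HV_x-VH_x+mQ,\qquad Q:=Sw-\tfrac12w^2 .
\]
Expanding $V_x$ gives \eqref{Heq}, and letting $x\to0$ gives \eqref{epseq}.

Put $z=w/H=u_x+S/H$. Then \eqref{ueq} reads $u_t=Hz_x+(m-1)Cz+SV/H$. Substitute this and the formula for $H_t$ into $z_t=u_{tx}+Cu_t/H-SH_t/H^2$. Using $C^2-S^2=4$, we get
\[
\cL z=2H_xz_x+\frac zH\left[CV+4(m-1)-mS^2+(\tfrac{3m}2-1)Sw\right].
\]
With \eqref{Heq} this is \eqref{weq}.

Finally, $V_t=(\partial_x+m/x)H_t-mSu_t$ and $H_{xx}+mH_x/x=V_x+mq/x+mSu_x$. Therefore
\[
\cL V=-\frac{mqV}x+m\Big(Q_x+\frac{mQ}x-S\big(Hz_x+Vz+(m-1)Cz\big)\Big).
\]
The large bracket equals $Cw^2/H-ww_x-mw^2/(2x)$, which gives \eqref{Veq}.
\end{proof}

Until the end of \S\ref{constr} we assume $m\geq2$, and set
\[
\beta=\frac1m,\qquad q_0=\frac{2m}{m+1},\qquad k=m-\frac2m\geq1,\qquad Y=qH^\beta w .
\]
The pair $u=0$, $H=q_0x$ is the Ricci-flat cone to which the Stenzel metrics are asymptotic. The function $Y$ is smooth and even in $x$.

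\begin{prop}\label{Yprop}
One has $\cP Y=0$, where $\cP=\partial_t-H\partial_x^2-b\,\partial_x+E/H$ and
\[
b=(m+2)q-2(1+\beta)H_x-V,\qquad E=8\big(1-H_x^2/q_0^2\big)+E'.
\]
Here $E'$ is a linear combination of $qV,\ CV,\ H_xV,\ V^2,\ Sw,\ w^2$ with coefficients depending only on $m$. Moreover
\begin{equation}\label{epsY}
\dot\eps=m\,\eps^{-\beta}\,Y(0,t)+\lim_{x\to0}qV .
\end{equation}
\end{prop}

\begin{proof}
Write $w=Y\varphi$, with $\varphi=xH^{a}$ and $a=-1-\beta$. Then $b=mq-V+2H\varphi_x/\varphi$, and $E$ is $H\cL\varphi/\varphi$ minus the bracket in \eqref{weq}. By \eqref{Heq},
\[
H\cL\varphi/\varphi=(1-m)q^2+qV+a\left[mS^2-mq^2-\tfrac m2w^2+H_x^2\right]-(q+aH_x)^2 .
\]
Now substitute $mS^2-mq^2=\beta(H_x-V)^2+2q(H_x-V)-4m$. The terms $q^2$ and $qH_x$ in $E$ cancel, and what remains is $8-2(1+\beta)^2H_x^2+E'$. Equation \eqref{epsY} is \eqref{epseq}.
\end{proof}

\section{Estimates Near the Lagrangian}\label{est}

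Set $\psi=x+\eps$. In this section the constants in $O(\cdot)$ depend only on $m$. We fix a sufficiently small $\delta=\delta(m)>0$.

\begin{defn}
Let $x'\le5\delta$. A pair $(u,H)$ which is smooth along $\RP^n$ is \emph{controlled} on $[0,x']$ if $\eps\le\delta$ and
\[
(1+q)(|w|+|V|)\le\psi^{1/6}\qquad\text{for }0<x\le x'.
\]
\end{defn}

By \eqref{epseq}, a controlled solution satisfies
\begin{equation}\label{slow}
|\dot\eps|\le m\,\eps^{1/6}.
\end{equation}

\begin{lemma}\label{ode}
Where $(u,H)$ is controlled, the following hold.
\begin{enumerate}
\item $q\ge1$ and $\psi/3\le H\le2\psi$. The functions $C-q$, $H_x$ and $(xS)_x$ are $O(1)$.
\item $|S|+|q-q_0|+|b-kq_0|=O(\eps/x+\psi^{1/6})$.
\item $b\geq q-O(\psi^{1/6})$, and $-O(\psi^{1/6})\le E\le O(\eps/\psi+\psi^{1/6})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating $(x^mH)_x=x^m(mC+V)$ and using $C\ge2$ gives $q\geq q_0-\psi^{1/6}\ge1$.

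The function $y=C-q$ tends to $0$ as $x\to0$, and by \eqref{defs}
\[
xq\,y_x=4+Sw-qV-y\big(y+(m+2)q\big).
\]
Note that $|S|\le C=q+y$. Wherever $y\le0$ the right side is positive, so $y>0$ for $x>0$. At $y=2/(m+1)$ and $q=q_0$ one has $y(y+(m+2)q)=4$. So the right side is negative wherever $y=2/(m+1)+K\psi^{1/6}$, provided $K=K(m)$ is large. Hence $y$ stays below this increasing function. Since $H_x=my+V$,
\begin{equation}\label{Hx}
-\psi^{1/6}\le H_x\le q_0+O(\psi^{1/6}).
\end{equation}
Thus $\max(x,\eps-x)\le H\le\eps+2x$.

Next, $(xS)_x=(Cw-Sy)/q$, and $xS\to\eps$ as $x\to0$. This proves (1). As $y>0$, it also gives $|xS|\le\eps+O(x\psi^{1/6})$. Using $C\le2+|S|$ in the first integration, we get $q\le q_0+\eps/x+O(\psi^{1/6})$. Then
\[
H_x\geq m(2-q)-\psi^{1/6}\ge q_0-O(\eps/x+\psi^{1/6}).
\]
Since $2(1+\beta)q_0=4$ and $kq_0=(m+2)q_0-4$, we obtain (2). By \eqref{Hx},
\[
b-q\geq(m+1)q-4-O(\psi^{1/6})\geq2m-4-O(\psi^{1/6}).
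\]
Finally $E'=O(\psi^{1/6})$, and the bounds on $E$ follow from those on $H_x$.
\end{proof}

\begin{lemma}\label{barrier}
There is $c_0=c_0(m)>0$ with the following property. Suppose that $\eps\le R\le\delta$ and that the solution is controlled on $[0,R]$, for all $t\in[t_1,t_2]$. Then for $0\le x\le R$:
\begin{enumerate}
\item $|Y(x,t_2)|\le2\sup_{[t_1,t_2]}|Y(R,\cdot)|+2e^{-c_0(t_2-t_1)/R}\sup_{[0,R]}|Y(\cdot,t_1)|$.
\item Let $\mu>0$. If $Y(R,t)\geq\mu$ on $[t_1,t_2]$ and $Y(\cdot,t_1)\geq\mu\,(1-c_0(t_2-t_1)/R)$ on $[0,R]$, then
\[
Y(x,t_2)\geq c_0\,\mu\,(\psi/R)^{1/3}.
\]
The same holds for $-Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=2-(x/R)^{1/6}\in[1,2]$. By Lemma \ref{ode} and $q^2x^{1/6}\geq H^{1/6}$,
\[
H\cP\chi=\tfrac16q\big(b-\tfrac56q\big)(x/R)^{1/6}+E\chi\geq\tfrac1{72}(H/R)^{1/6}-O(\psi^{1/6}).
\]
For small $\delta$ the first term dominates. Hence $\cP\chi\geq c\chi/R$ for some $c=c(m)>0$. Now compare $\pm Y$ with $\chi\,(M_1+M_2e^{-c(t-t_1)/R})$, where $M_1,M_2$ are the two suprema. The difference cannot have a maximum at $x=0$, because $Y_x=0$ and $\chi_x=-\infty$ there. The maximum principle gives (1).

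For (2), let
\[
\phi=(\psi/R)^{1/3}e^{-s},\qquad s=K\eps/\psi,\qquad \lambda=\tfrac13+s,\qquad h=H/\psi .
\]
Then $\frac13\le h\le\min(2,q)$, and $\phi_x=\lambda\phi/\psi$. A direct computation gives
\[
-H\cP\phi/\phi=h^2(\lambda^2-s)+h\lambda(b-h)-E-h\dot\eps(\lambda-K).
\]
We have $\lambda^2-s\geq\frac12s^2+\frac1{18}$. By Lemma \ref{ode} and \eqref{slow}, the right side is therefore at least
\[
\tfrac19\big(\tfrac12s^2+\tfrac1{18}\big)-O(s/K)-O(K\psi^{1/6}).
\]
This has a positive lower bound if we choose $K=K(m)$ large and then $\delta$ small. Since $\phi/H\geq e^{-K}/(4R)$, we get $\cP\phi\le-c'/R$ with $c'=c'(m)>0$. Hence
\[
\underline Y=\frac\mu2\Big(\phi-\frac{c'(t_2-t)}{2R}\,\chi\Big)
\]
satisfies $\cP\underline Y\le0$. As $\phi\le2$, it lies below $Y$ at $x=R$, and also at $t=t_1$ if $c_0\le c'/4$. It has positive slope at $x=0$, so $Y-\underline Y$ has no minimum there. Thus $Y\geq\underline Y$, which gives (2).
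\end{proof}

\begin{lemma}\label{Vlem}
Suppose the solution is controlled on $[0,\delta]$ for $t\in[0,t']$. Suppose also that $|V|+w^2\le x\psi^{-2/3}$ when $t=0$ and when $x=\delta$. Then $q|V|=O(\psi^{1/3})$ on $[0,\delta]\times[0,t']$.
\end{lemma}

\begin{proof}
Let $W=\pm V+w^2$. The bracket in \eqref{weq} is $-mq^2+O(1)$. So \eqref{weq} and \eqref{Veq} give
\[
H\cL W+mq^2W\le\big(-mq^2+O(q)\big)w^2+m|w||Hw_x|-2H^2w_x^2\le O(w^2).
\]
For $U=W/x$ this becomes
\[
U_t-HU_{xx}-\big((m+2)q-V\big)U_x+\frac VxU\le O\Big(\frac{qw^2}{H^2}\Big)=O(\psi^{-5/3}).
\]
The operator on the left, applied to $\psi^{-2/3}$, gives at least
\[
\psi^{-5/3}\left[\tfrac23\big((m+2)q-\tfrac53q\big)-O(\psi^{1/6})\right]\geq\psi^{-5/3}.
\]
At $x=0$ we have $U_x=w_x^2\ge0$, while $\psi^{-2/3}$ has negative slope. The maximum principle gives $U\le O(\psi^{-2/3})$. Hence $q|V|\le O(H\psi^{-2/3})=O(\psi^{1/3})$.
\end{proof}

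By Lemma \ref{ode}, in the region $\eps\ll x\ll1$ the equation $\cP Y=0$ is close to
\begin{equation}\label{cone}
Z_t=q_0\,(xZ_{xx}+kZ_x),\qquad x>0 .
\end{equation}

\begin{lemma}\label{liouville}
Let $0<\alpha<1$, and let $Z$ solve \eqref{cone} for $t$ in an interval $I$, with $|Z|\le K(1+x+|t|)^\alpha$. Then $Z$ is determined by its values at any earlier time. If $I$ is unbounded below, then $Z$ is constant. If $I=[0,\infty)$ and $Z(x,0)=1$ for large $x$, then $Z(1,t)\to1$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Because $k\ge1$, the function $x-\log x+kq_0(t-t_1)$ is a positive supersolution for $t\geq t_1$. It dominates $|Z|$ as $x\to0$ and as $x\to\infty$, so the maximum principle gives uniqueness. Hence $Z$ is given by the squared Bessel kernel \cite[Chapter XI]{RY}:
\[
Z\Big(x,t_1+\frac s{q_0}\Big)=\sum_{j\geq0}e^{-x/s}\frac{(x/s)^j}{j!}\int_0^\infty Z(sy,t_1)\,\frac{y^{j+k-1}e^{-y}}{\Gamma(j+k)}\,dy .
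\]
The last claim follows by letting $s\to\infty$.

If $I$ is unbounded below, fix $t=t_1+s/q_0$ and let $s\to\infty$. The integrals are bounded by a constant times $(1+j)s^\alpha$. So $Z(x,t)-Z(x',t)$ is bounded by a constant times $s^{\alpha-1}$, which tends to $0$. Thus $Z_x=0$, and then $Z_t=0$.
\end{proof}

\section{Construction of Singular Solutions}\label{constr}

Set $\alpha=\frac75\beta+\frac14$. Since $\beta\le\frac12$,
\begin{equation}\label{exps}
\alpha<1,\qquad 1.41\,(\beta+\tfrac16)<\alpha,\qquad \tfrac57\alpha=\beta+\tfrac5{28}>\beta+\tfrac16 .
\end{equation}
Fix a smooth function $f:[0,\infty)\to[-1,1]$ with $f=-1$ on $[0,1]$ and $f=1$ on $[2,\infty)$. Let $Z_f$ be the bounded solution of \eqref{cone} with initial value $f$. By Lemma \ref{liouville} there is $t_*$ with $Z_f(1,t)\geq\frac34$ for $t\geq t_*$. Put
\[
\Lambda=t_*+1+13/c_0 .
\]
Our solutions depend on a small scale $L$ and on a parameter
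\[
\eps_0\in I_L:=[L^{1.41},L^{1.1}].
\]
They will be studied for $t\le\Lambda L$. Constants in this section are independent of $L$ and $\eps_0$, and $o(1)$ refers to $L\to0$.

\subsection{Initial data}

\begin{lemma}\label{init}
For small $L$ and $\eps_0\in I_L$ there is a symmetric $J_0$ compatible with $\omega_{FS}$ such that $\eps=\eps_0$ and
\[
V=0,\qquad Y=L^\alpha f(x/L),\qquad (1+q)|w|=o(1)\,\psi^{1/6}\qquad\text{for }x\le4\delta .
\]
It depends continuously on $\eps_0$ in $C^\infty$. These structures are uniformly bounded in every $C^l$ on $\{x\geq\delta/4\}$.
\end{lemma}

\begin{proof}
The conditions on $V$ and $Y$ form a first order system for $(u,H)$. For $x\le L$, in the variable $v=x^2$, it reads
\[
2vH_v=m\Big(A-H+\frac vA\Big),\qquad 2vA_v=\frac AH\Big(H-A+\frac vA-vL^\alpha H^{-1-\beta}\Big).
\]
This is a Briot--Bouquet system. At $v=0$, $A=H=\eps_0$ the right sides vanish, and the linearization has exponents $0$ and $-(m+1)/2$. Neither is a positive integer. So there is a unique analytic solution with this initial value, and it depends analytically on $\eps_0$.

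On any $[0,x']\subset[0,5\delta]$ where this solution is controlled, Lemma \ref{ode} bounds $u$ and $\log H$ away from $x=0$. There
\[
(1+q)|w|\le2L^\alpha H^{-\beta}=o(1)\,\psi^{1/6},
\]
by \eqref{exps} and $\psi\geq L^{1.41}$. So the solution extends to $[0,5\delta]$ and is controlled. The ODE then gives uniform $C^l$ bounds on $[\delta/4,5\delta]$. Finally, use a fixed cutoff on $[4\delta,5\delta]$ to interpolate between $(u,H)$ and the Fubini--Study values.
\end{proof}

\subsection{Trapped solutions}

Fix $K_0>0$ such that all these initial data have $\cF\le K_0/4$ on $\{x\geq\delta\}$.

\begin{defn}
The solution of \eqref{flow} starting at $(\omega_{FS},J_0)$ is \emph{trapped} on a time interval if, throughout that interval,
\[
(1+q)(|w|+|V|)\le\psi^{1/6}\ \text{ on }\{x\le3\delta\},\qquad \cF\le K_0\ \text{ on }\{x\geq\delta\}.
\]
It is \emph{strictly trapped} if these hold with the right sides halved.
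\end{defn}

The initial data are strictly trapped. By \eqref{slow}, a trapped solution has $|\frac d{dt}\eps^{5/6}|\le m$. Since $L=o(L^{11/12})$, it follows that $\eps\le2L^{1.1}$ for $t\le\Lambda L$. In particular a trapped solution is controlled.

\begin{lemma}\label{trap}
Let $L$ be small, and suppose the solution is trapped on $[0,t']$ with $t'\le\Lambda L$.
\begin{enumerate}
\item On $\{x\le\delta\}$ one has $|Y|\le6L^\alpha$ and $q|V|\le K\psi^{1/3}$, with $K=K(m)$.
\item If also $|Y|\le K'\psi^{5\alpha/7}$ on $\{x\le\delta\}$, and $L$ is small in terms of $K'$, then the solution is strictly trapped on $[0,t']$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[\delta/4,3\delta]$ the functions $u,\log H,u_x,H_x$ are bounded, by Lemma \ref{ode}. So $u_t-Hu_{xx}$ and $H_t-HH_{xx}$ are bounded, by \eqref{ueq} and \eqref{Heq}. Interior H\"older, $L^p$ and Schauder estimates \cite{Li} then bound all derivatives of $u$ and $H$ on $[\delta/2,2\delta]\times[0,t']$. On this set $Y,w,V$ and $\cF$ therefore differ from their initial values by $O(L)$.

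In particular $|Y(\delta,t)|\le2L^\alpha$, and the hypotheses of Lemma \ref{Vlem} hold. Lemma \ref{barrier}(1) with $R=\delta$ and Lemma \ref{Vlem} give (1).

For (2), the maximum principle for \eqref{basic} on $\{x\geq\delta\}$ gives $\cF\le K_0/4+O(L)\le K_0/2$. On $\{x\geq\delta\}$ the tensor $\partial_tg$ is bounded. So $u$ and $H$ differ from their initial values by $O(L)$ on $[\frac32\delta,4\delta]$. The radial sectional curvatures are bounded too. They are $-a''/a$, where $a$ runs over $\sqrt H$ and $\sqrt x\,e^{\pm u/2}$, and primes denote derivatives in arclength. By interpolation, $u$ and $H$ differ from their initial values by $o(1)$ in $C^1([2\delta,3\delta])$. Together with the first paragraph, this gives $|w|+|V|=o(1)$ on $[\delta,3\delta]$.

On $\{x\le\delta\}$ we have $(1+q)|V|\le2K\psi^{1/3}\le\frac14\psi^{1/6}$, since $\delta$ is small. Also, by \eqref{exps},
\[
(1+q)|w|\le4\min\big(K'\psi^{5/28},\,6L^\alpha\psi^{-\beta}\big).
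\]
This is at most $\frac14\psi^{1/6}$. Use the first entry when $\psi$ is below a constant depending on $K'$, and the second entry otherwise.
\end{proof}

\begin{lemma}\label{extend}
If the maximal existence time satisfies $T\le\Lambda L$ and the solution is trapped on $[0,T)$, then $\eps(t)\to0$ as $t\to T$.
\end{lemma}

\begin{proof}
If not, then $\eps$ is bounded below, by \eqref{slow}. By Lemma \ref{ode}, the functions $H$ and $A=\frac12\big(xS+\sqrt{(xS)^2+4x^2}\big)$ are then equicontinuous on $[0,3\delta]$, and bounded above and away from zero. By \eqref{tip}, the metrics $g(t)$, viewed on a fixed disc bundle in $T^*\RP^n$, are equicontinuous and uniformly equivalent. The points $P_i$ of Lemma \ref{blow} eventually lie in $\{x\le\delta\}$, because $\cF\le K_0$ elsewhere. This contradicts that lemma.
\end{proof}

\subsection{The main estimate}

The next proposition uses smoothness on the whole interval $[0,\Lambda L]$, both before and after the time at which the estimate is claimed.

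\begin{prop}\label{key}
There is $K_1$ with the following property. If $L$ is small and the solution is smooth and trapped on $[0,\Lambda L]$, then
\[
|Y(x,t)|\le K_1\big(x+\eps(t)^{5/7}\big)^\alpha\qquad\text{for }x\le\delta,\quad 0\le t\le\Lambda L .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the sign of $Y$ at late times.} We claim that
\begin{equation}\label{late}
Y\geq0\qquad\text{for }x\le L,\quad(\Lambda-1)L\le t\le\Lambda L .
\end{equation}
The functions $L^{-\alpha}Y(Lx,Lt)$ are bounded by $6$ and have initial value $f$. Since $\eps=o(L)$, Lemma \ref{ode} shows that the coefficients of their equations converge to those of \eqref{cone}, locally uniformly in $x>0$. By $L^p$ estimates and Lemma \ref{liouville}, they converge to $Z_f$, locally uniformly on $(0,\infty)\times[0,\Lambda]$. So $Y(L,t)\geq\frac12L^\alpha$ for $t_*L\le t\le\Lambda L$.

Apply Lemma \ref{barrier}(2) with $R=L$, $\mu=\frac12L^\alpha$, $t_1=t_*L$ and $t_2\geq(\Lambda-1)L$. Its hypothesis at $t_1$ holds because $\frac12(1-13)=-6$. This proves \eqref{late}.

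\emph{Step 2: blow-up.} Let
\[
\Gamma=\max\left\{\frac{|Y(x,t)|}{\big(x+|t-t_0|+\eps(t_0)^{5/7}\big)^\alpha}\ :\ x\le\delta,\ \ t,t_0\in[0,\Lambda L]\right\}.
\]
It suffices to bound $\Gamma$. Suppose instead that $\Gamma\to\infty$ along a sequence of solutions with $L\to0$. Let the maximum be attained at $(x^*,t^*,t_0)$, and put
\[
R=x^*+|t^*-t_0|+\eps(t_0)^{5/7},\qquad \tilde Y(x,t)=\frac{Y(Rx,t_0+Rt)}{\Gamma R^\alpha}.
\]
Since $\Gamma R^\alpha\le6L^\alpha$, we have $R/L\to0$. Also
\[
|\tilde Y|\le(1+x+|t|)^\alpha,\qquad \eps(t_0)\le R^{7/5}.
\]
By \eqref{slow}, $\eps=o(R)$ on every bounded interval of rescaled time. As in Step 1, a subsequence of $\tilde Y$ converges, locally uniformly in $x>0$, to a solution $Z$ of \eqref{cone}.

The rescaled time intervals have length $\Lambda L/R\to\infty$. After passing to a further subsequence, we are in one of three cases.
\begin{enumerate}
\item[(A)] Both endpoints tend to infinity.
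\item[(B)] The initial endpoint converges. The initial values of $\tilde Y$ are negative constants on $[0,L/R]$, and they are bounded, so we may assume they converge.
\item[(C)] The final endpoint converges.
\end{enumerate}
In each case Lemma \ref{liouville} shows that $Z$ is a constant $\zeta$. In case (B) we have $\zeta\le0$. In case (C) we have $\zeta\geq0$, by \eqref{late}.

\emph{Step 3: $\zeta\neq0$.} Suppose $\zeta=0$. Apply Lemma \ref{barrier}(1) at radius $R$ with $t_2=t^*$, and recall that $|Y(x^*,t^*)|=\Gamma R^\alpha$. In case (B), take $t_1=0$; this gives $1\le o(1)$. In the other cases, take $t_1=t^*-jR$; this gives
\[
1\le o(1)+2e^{-c_0j}(3+j)^\alpha ,
\]
which is false for a large fixed $j$.

\emph{Step 4: the drift of $\eps$.} Let $\pm$ be the sign of $\zeta$. For $t_2\in[0,\Lambda L]$ with $|t_2-t_0|\le R$, apply Lemma \ref{barrier}(2) to $\pm Y$ at radius $R$, with $\mu=\frac12|\zeta|\Gamma R^\alpha$. In case (B), take $t_1=0$. In the other cases, take $t_1=t_2-jR$, where $j$ is fixed with
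\[
\tfrac12|\zeta|(c_0j-1)\geq(3+j)^\alpha .
\]
Such a $j$ exists because $\alpha<1$. Since $\Gamma\to\infty$, we conclude that eventually
\[
\pm Y(0,t)\geq R^{\alpha-1/3}\eps(t)^{1/3}\qquad\text{for }|t-t_0|\le R .
\]
By \eqref{epsY} and Lemma \ref{trap}(1),
\[
\pm\dot\eps\geq\eps^{1/3}\big(2R^{\alpha-1/3}\eps^{-\beta}-K\big).
\]
Whenever $\eps\le R^{7/5}$ we have $R^{\alpha-1/3}\eps^{-\beta}\geq R^{-1/12}\geq K$, and therefore
\[
\pm\frac d{dt}\eps^{\beta+2/3}\geq\tfrac23R^{\alpha-1/3}.
\]

Now move away from $t_0$ for a time $R$, forwards if $\zeta<0$ and backwards if $\zeta>0$. We stay inside $[0,\Lambda L]$, because $\zeta<0$ excludes case (C) and $\zeta>0$ excludes case (B). Along the way $\eps$ decreases, so it remains at most $R^{7/5}$. It also remains positive. Hence
\[
R^{\frac75\beta+\frac{14}{15}}\geq\eps(t_0)^{\beta+2/3}\geq\tfrac23R^{\alpha+2/3}=\tfrac23R^{\frac75\beta+\frac{11}{12}} .
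\]
Since $\frac{14}{15}>\frac{11}{12}$ and $R\to0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $L$ small, with $\Lambda L<\eta$. Let $\mathcal S\subset I_L$ be the set of $\eps_0$ for which the solution is smooth and trapped on $[0,\Lambda L]$.

\emph{The set $\mathcal S$ is open in $I_L$.} For $\eps_0\in\mathcal S$, Proposition \ref{key} gives $|Y|\le2K_1\psi^{5\alpha/7}$. By Lemma \ref{trap}(2) the solution is strictly trapped. Openness follows from continuous dependence on the initial data.

\emph{The set $\mathcal S$ contains $L^{1.1}$.} While this solution is trapped, \eqref{slow} gives $\eps\geq\frac12L^{1.1}$. Hence $|Y|\le6L^\alpha\le12\psi^{5\alpha/7}$, and the solution is strictly trapped by Lemma \ref{trap}(2). By continuity in time, it is trapped on $[0,T)\cap[0,\Lambda L]$. By Lemma \ref{extend}, $T>\Lambda L$.

\emph{The set $\mathcal S$ does not contain $L^{1.41}$.} Otherwise Proposition \ref{key} at $x=t=0$ would give $L^\alpha\le K_1L^{1.41\cdot5\alpha/7}$. This fails for small $L$, since $1.41\cdot\frac57>1$.

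It follows that $\eps^*=\inf\mathcal S$ does not belong to $\mathcal S$. Let $T$ be the maximal existence time of the solution with $\eps_0=\eps^*$. This solution is a limit of trapped solutions, so it is trapped on $[0,T)\cap[0,\Lambda L]$. As $\eps^*\notin\mathcal S$, we must have $T\le\Lambda L<\eta$.

By Lemma \ref{extend}, $\eps(t)\to0$ as $t\to T$, and then \eqref{slow} gives $\eps(t)^{5/6}\le m(T-t)$. Finally, $\RP^n$ is totally geodesic with sectional curvature $1/\eps$, which gives the lower bound on $|\Rm|$.
\end{proof}

\section{A Long Time Existence Obstruction in Dimension Four}\label{four}

In dimension four the torsion $N$ of the Chern connection $\nabla$ takes values in an irreducible two-dimensional complex representation of $U(2)$. So $|N|^2$ is a constant multiple of $|DJ|^2$. We normalize the norm so that $|N|^2=w^2/H$ in \eqref{chern}. Where $N\ne0$, its image is a $J$-invariant real $2$-plane $\Pi$.

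\begin{prop}\label{Nev}
Along any four-dimensional solution of \eqref{flow},
\[
(\partial_t-\Delta)|N|^2=-2|\nabla N|^2-2|N|^2\tr_\Pi\Ric-\tfrac14|N|^4 .
\]
\end{prop}

\begin{proof}
By \cite[Proposition 7.8]{ST}, or \cite[Theorem B]{Kel}, the quantity $(\partial_t-\Delta)|N|^2+2|\nabla N|^2$ is a universal $U(2)$-invariant expression of the form
\[
\Rm*N*N+\nabla N*N*N+N*N*N*N .
\]
Under the center of $U(2)$, the tensor $N$ has weights $\pm3$, $\nabla N$ has weights $\pm2,\pm4$, and $\Rm$ has weights $0,\pm2,\pm4$. So the middle term vanishes. In the first term, only $N\otimes\bar N\in\mathbb R\oplus\mathfrak{su}(2)$ and the weight zero part of $\Rm$ contribute.

That part of $\Rm$ consists of $\Scal$, $W^+(\omega,\omega)$, the traceless $J$-invariant Ricci tensor, and $W^-$. The tensor $W^-$ lies in an irreducible five-dimensional representation and cannot contribute. On an almost K\"ahler four-manifold, $W^+(\omega,\omega)$ is a universal linear combination of $\Scal$ and $|N|^2$ (see \cite[\S2]{Ba}). The only quartic invariant of $N$ is $|N|^4$. Hence the expression equals
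\[
\big(a_1\tr_\Pi\Ric+a_2\Scal+a_3|N|^2\big)|N|^2
\]
for universal constants $a_1,a_2,a_3$.

We evaluate these on symmetric solutions with $m=1$. Put $\nu=w/\sqrt H$. At a fixed point of $M$, the heat operator on functions of $(x,t)$ is $\cL-H_x\partial_x$. So \eqref{Heq} and \eqref{weq} give
\[
H(\partial_t-\Delta)\nu=\nu\left[CV-\tfrac14H_x^2-\tfrac12q^2-\tfrac12S^2+\tfrac12Sw-\tfrac14w^2\right].
\]
By \eqref{chern},
\[
H\big(|\nabla N|^2-|\nabla\nu|^2\big)=\nu^2\left[(V-\tfrac12H_x)^2+\tfrac12q^2+\tfrac18(w-2S)^2\right].
\]
The two brackets sum to $qV-\frac18w^2$. Therefore
\[
(\partial_t-\Delta)\nu^2+2|\nabla N|^2=2\nu^2\,V/x-\tfrac14\nu^4 .
\]
By \eqref{ric}, $V/x=-\tr_\Pi\Ric$. At a given point $w$, $V$ and $\Scal$ can be prescribed independently, by choosing $u_x$, $H_x$ and $H_{xx}$. Thus $(a_1,a_2,a_3)=(-2,0,-\frac14)$.
\end{proof}

\begin{cor}\label{Nbound}
If a compact four-dimensional solution has $\Ric\geq-Kg$ with $K\geq0$, then $|N|^2\le16K+4/t$.
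\end{cor}

\begin{proof}
We have $(\partial_t-\Delta)|N|^2\le4K|N|^2-\frac14|N|^4$, and $16K+4/t$ is a supersolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
Suppose $|\Ric|+|DJ|^2$ is bounded on $[0,T)$. By \eqref{basic}, $|\partial_tg|$ is bounded. So $g(t)$ converges uniformly to a continuous Riemannian metric as $t\to T$. In a fixed finite atlas the metrics $g(t)$ are then equicontinuous and uniformly equivalent, which contradicts Lemma \ref{blow}. In dimension four, a bound on $|\Ric|$ gives a bound on $|DJ|^2$ by Corollary \ref{Nbound}.
\end{proof}

\section{Remarks and Open Problems}\label{open}

The main remaining problem is \eqref{conj} in dimension four. On the cone $u=0$, $H=q_0x$, the bracket in \eqref{weq} equals
\[
\frac{4(m^2-m-1)}{(m+1)^2}.
\]
This is positive for $m\geq2$ and negative for $m=1$. The instability behind Theorem \ref{main} is therefore absent for the Eguchi--Hanson metric, and our examples give no evidence against the four-dimensional conjecture.

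Our examples have $T^*<\infty$, and the proof uses their symmetry throughout. We expect, but have not proved, that a Lagrangian sphere in any symplectic manifold of dimension at least six can be collapsed in the same way. For a quintic threefold this would give $T<\infty=T^*$.

Finally, we do not know whether $|\Ric|$ alone must be unbounded at a finite time singularity when $2n\geq6$.

\end{document}
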